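\documentclass[oneside,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ddc}{dd^c}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\hz}{\hat z}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{Subsolutions and $L^\infty$ estimates: the exact regularity threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

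\begin{document}

\begin{abstract}
We determine exactly how regular a subsolution of the complex Monge--Amp\`ere equation must be to force a continuous solution. In dimension $n\ge2$, the condition on its modulus of continuity $\varpi$ is
$\int_0\varpi(t)\,dt/(t|\log t|)<\infty$.
It is necessary and sufficient on every strictly pseudoconvex domain and on every compact K\"ahler manifold. In the compact case it is also the exact condition for boundedness.

Sufficiency comes from a De Giorgi iteration that is linear in $\varpi$. It gives $L^\infty$ estimates for fully nonlinear equations with a $\mathcal D$-subsolution, and Green function estimates for K\"ahler metrics, without any entropy bound.

Necessity comes from perturbations concentrated along a family of covering surfaces whose sheets record the time elapsed along a Brownian path.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about a priori $L^\infty$ estimates in which the data are controlled by a subsolution instead of an integral norm.

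Let $(X,\rho)$ be a connected compact K\"ahler manifold of dimension $n$, and let $\Omega\Subset\C^n$ be a smoothly bounded strictly pseudoconvex domain. The model problems are
\begin{equation}\label{eq:compact}
(\rho+\ddc u)^n=\mu,\qquad u\in\PSH(X,\rho),
\end{equation}
and
\begin{equation}\label{eq:dirichlet}
(\ddc u)^n=\mu,\qquad u\in\PSH(\Omega),\qquad u|_{\partial\Omega}=g.
\end{equation}

The uniform estimate for \eqref{eq:compact} goes back to Yau \cite{Yau}. Ko{\l}odziej \cite{Kol98} extended it to densities in $L^p$ and in Orlicz spaces, and Guo--Phong--Tong \cite{GPT} found a proof that applies to many other operators. Building on this and on work of Sui--Sun \cite{SS}, Fang--Ma--Wu \cite{FMW} reduced the estimate for a general admissible operator to an entropy bound for a single determinant.

Such integral conditions are only sufficient. The existence of a subsolution is automatically necessary, and Ko{\l}odziej \cite{Kol95} proved that a bounded subsolution of \eqref{eq:dirichlet} yields a bounded solution. He asked whether a continuous subsolution yields a continuous solution, and whether the bounded subsolution theorem holds for \eqref{eq:compact}; see \cite[Questions 14 and 15]{DGZ}, and \cite{Cont} for a recent discussion. H\"older subsolutions suffice in both problems \cite{DDGHKZ,Ngu20}. The best previous result for \eqref{eq:dirichlet} is due to Ko{\l}odziej--Nguyen \cite{KN} and Charabati--Zeriahi \cite[Theorem 4]{CZ}. It gives a continuous solution when the modulus of continuity $\varpi$ of the subsolution satisfies
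\begin{equation}\label{eq:KN}
\int_0^{1/2}\frac{\varpi(t)^{1/n}}{t\,|\log t|}\,dt<\infty .
\end{equation}

We find the exact condition. A \emph{modulus} is a continuous, concave, nondecreasing function $\varpi\not\equiv0$ on $[0,\infty)$ with $\varpi(0)=0$. We write $[v]_\varpi$ for the least $C$ such that $|v(x)-v(x')|\le C\varpi(\dist(x,x'))$ for all $x,x'$.

\begin{thm}[The subsolution threshold]\label{thm:main}
Let $n\ge2$, fix $\Omega$ and $(X,\rho)$ as above, and let $\varpi$ be a modulus. The following are equivalent.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The modulus satisfies
\begin{equation}\label{D}\tag{D}
\int_0^{1/2}\frac{\varpi(t)}{t\,|\log t|}\,dt<\infty .
\end{equation}
\item If $v\in\PSH(\Omega)$ has zero boundary values, $[v]_\varpi<\infty$, and $0\le\mu\le(\ddc v)^n$, then \eqref{eq:dirichlet} has a solution in $C(\overline\Omega)$ for every $g\in C(\partial\Omega)$.
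\item If $v\in\PSH(X,\rho)$, $[v]_\varpi<\infty$, $\mu(X)=\int_X\rho^n$, and $0\le\mu\le A(\rho+\ddc v)^n$ for some constant $A$, then \eqref{eq:compact} has a continuous solution.
\item Under the hypotheses of \textup{(3)}, equation \eqref{eq:compact} has a bounded solution.
\end{enumerate}
\end{thm}

For $\varpi(t)=(\log\log\frac1t)^{-a}$, the subsolution principle thus holds exactly when $a>1$, while \eqref{eq:KN} requires $a>n$. The threshold depends neither on the dimension nor on the geometry. In particular, continuity alone is not enough in either of Ko{\l}odziej's questions.

The estimate extends to fully nonlinear equations
\begin{equation}\label{eq:general}
F_x(\omega+\ddc u)=f(x),\qquad \omega+\ddc u\in\mathcal A_x,\qquad \sup_Xu=0 .
\end{equation}
Following \cite{FMW}, call $(\omega,\chi,\gamma)$ a \emph{$\mathcal D$-subsolution} if $P^n\le e^{\gamma(x)}\rho^n$ for every form $P\ge0$ at $x$ such that $\omega-\chi+P\in\mathcal A_x$ and $F_x(\omega-\chi+P)\le f(x)$.

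\begin{thm}\label{thm:Dsub}
Let $u\in C^\infty(X)$ solve \eqref{eq:general}, and let $(\omega,\chi,\gamma)$ be a $\mathcal D$-subsolution with $\chi$ K\"ahler. Suppose that
\[
e^\gamma\rho^n\le(K\rho+\ddc v)^n,\qquad v\in\PSH(X,K\rho),\qquad [v]_\varpi\le1,
\]
where $\varpi$ satisfies \eqref{D}. Then
\[
\|u\|_{L^\infty}\le C(X,\rho,\chi,K,\varpi)+\frac{\int_X(-u)e^\gamma\rho^n}{\int_X\chi^n}.
\]
If $\omega+\ddc u\ge-b\rho$, the last te$ is bounded in terms of $b$, $\omega$ and the same data. If $n\ge2$ and \eqref{D} fails, no such estimate holds, even for the Monge--Amp\`ere operator.
\end{thm}

The lower bound on $\omega+\ddc u$ holds for the $J$-equation, the inverse $\sigma_k$ equations and the supercritical dHYM equation. Unlike \cite{FMW}, Theorem \ref{thm:Dsub} requires no entropy bound, but it does not treat big classes.

Two ideas enter the proof. For sufficiency, we compare $v$ with its mollification, as in \cite{DDGHKZ,KN}, but we iterate on the sublevel sets of $u-\eta v$ with $\eta$ small. The form $\eta\,\ddc v$ then accounts for $n-1$ factors of the Monge--Amp\`ere measure at a fixed cost. The iteration becomes linear in $\varpi$, and the root in \eqref{eq:KN} disappears.

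For necessity, we are guided by Gaveau's description \cite{Gav} of the solution as the value of a controlled diffusion. We let a Brownian path follow a complex curve inside a thin tube whose width grows from $\exp(-2^{k+1})$ to $\exp(-2^k)$ in one step. Each step changes the solution by about $\varpi(\exp(-2^k))$. To preserve the modulus of the subsolution, different steps must take place on different sheets, so the curve has to record the elapsed time. We use universal covers of lattice complements, on which Brownian motion escapes at a linear rate (compare \cite{LM}). The sheets are separated by a rapidly converging series, in the spirit of Wermer's example \cite{Wer}.

Section \ref{sec:tools} collects the tools. Section \ref{sec:positive} proves the estimates under \eqref{D}. Section \ref{sec:clocks} constructs the covering surfaces, and Section \ref{sec:thin} turns them into plurisubharmonic perturbations. Section \ref{sec:examples} proves necessity and gives an application to Green functions.

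\section{Moduli of continuity and technical tools}\label{sec:tools}

We write $\ddc=i\partial\bar\partial$. The substitution $t=\exp(-e^x)$ and monotonicity show that, for any $q>1$ and $K>0$, condition \eqref{D} is equivalent to the convergence of either of the series
\begin{equation}\label{eq:series}
\sum_k\varpi\bigl(\exp(-q^k)\bigr),\qquad \sum_k16^k\,\varpi\bigl(\exp(-e^{K16^k})\bigr).
\end{equation}
It is unchanged when $\varpi$ is multiplied by a positive constant. By concavity, $\varpi(t)/t$ is nonincreasing.

We use the following standard results. Where no source is given, see \cite{GZ17}.
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item Let $u,\phi$ be bounded psh functions on $D\subset\C^n$, and let $R$ be a product of $n-1$ currents $\ddc u_j$ with $u_j$ bounded and psh. Then $\ddc\max(u,\phi)\wedge R=\ddc u\wedge R$ on $\{u>\phi\}$. If $\{u<\phi\}\Subset D$, then
$\int_{\{u<\phi\}}\ddc\phi\wedge R\le\int_{\{u<\phi\}}\ddc u\wedge R$.
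One may integrate by parts against $R$ with differences of bounded psh functions, one of which has compact support.
\item For a ball $B$ and a Borel set $E\Subset B$, we have $|E|\le C\exp(-c\operatorname{cap}(E)^{-1/n})$. Here $\operatorname{cap}(E)$ is the supremum of $\int_E(\ddc\psi)^n$ over $\psi\in\PSH(B)$ with $-1\le\psi\le0$ \cite{ACKPZ}.
\item If $\mu\le(\ddc v)^n$ for a bounded $v\in\PSH(\Omega)$ with continuous boundary values $g$, then \eqref{eq:dirichlet} has a bounded solution, and $u(x)\to g(\zeta)$ as $x\to\zeta\in\partial\Omega$ \cite{Kol95}.
\item If $U$ is bounded and psh, $\Theta$ is K\"ahler, and $(\ddc U)^n\ge f^n\Theta^n$ with $f\ge0$ bounded, then $\ddc U\wedge\Theta^{n-1}\ge f\Theta^n$ \cite{Din}. Minimizing over constant forms $\Theta$ shows that a lower bound for $\det(U_{j\bar k})^{1/n}$ is preserved by convolution.
\item Let $\chi$ be K\"ahler on $X$. Every non-pluripolar measure of mass $\int_X\chi^n$ is $(\chi+\ddc\varphi)^n$ for some $\varphi$ in the class $\mathcal E(X,\chi)$, and the comparison principle holds in this class \cite{GZ07}. By the Chern--Levine--Nirenberg inequality, for $\varphi\in\PSH(X,\chi)$ with $\sup\varphi=0$ and bounded $v\in\PSH(X,K\rho)$,
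\[
\int_X(-\varphi)(K\rho+\ddc v)^n\le C(X,\rho,\chi,K,\osc v).
\]
\end{enumerate}

\section{$L^\infty$ estimates under the Dini condition}\label{sec:positive}

In this section $\varpi$ satisfies \eqref{D}.

\subsection{De Giorgi iteration}

\begin{prop}\label{prop:stab}
Let $D\Subset D'\Subset\C^n$ be open and let $\eps>0$. There is $\delta=\delta(D,D',\varpi,\eps)>0$ with the following property. Let $v\in\PSH(D')$ satisfy $[v]_\varpi\le1$, and let $u,\phi$ be bounded psh functions on $D$ with
\[
(\ddc u)^n\le(\ddc v)^n,\qquad \{u<\phi\}\Subset D,\qquad \int_{\{u<\phi\}}(\ddc u)^n\le\delta .
\]
Then $u\ge\phi-\eps$.
\end{prop}

\begin{proof}
Normalize $\sup v=0$, so that $v\ge-K$ with $K=\varpi(\operatorname{diam}D')$. Put $\eta=\min\{1,\eps/2K\}$, and for $s\ge0$ set
\[
\Phi=\phi+\eta v,\qquad D_s=\{u<\Phi-s\},\qquad m(s)=\int_{D_s}(\ddc u)^n .
\]
If $\psi$ is psh and $-1\le\psi\le0$, then $D_{s+d}\subset\{u<\Phi-s+d\psi\}\subset D_s$. Hence $d^n\operatorname{cap}(D_{s+d})\le m(s)$ by (T1), and (T2) gives
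\begin{equation}\label{eq:vol}
|D_{s+d}|\le C\exp\bigl(-c\,d\,m(s)^{-1/n}\bigr).
\end{equation}

For small $r$, let $v_r$ be the standard mollification of $v$. Write $\theta=\ddc v$ and $\theta_r=\ddc v_r$. Then $0\le v_r-v\le\varpi(r)$ and $\theta_r^n\le Cr^{-2n}dV$. We claim that, for $d\ge\varpi(r)$,
\begin{equation}\label{eq:rec}
m(s+2d)\le Cr^{-2n}|D_{s+d}|+\Bigl(\frac2\eta\Bigr)^{n-1}\frac{\varpi(r)}d\,m(s).
\end{equation}

Let $\psi_j=\max(u,\Phi-s-jd)$ for $j=1,2$, and $\vartheta=(\psi_1-\psi_2)/d$. The function $\vartheta$ takes values in $[0,1]$, equals $1$ on $D_{s+2d}$, and vanishes off $D_{s+d}$. With $R=\sum_{j=0}^{n-1}\theta^j\wedge\theta_r^{n-1-j}$, integration by parts gives
\[
m(s+2d)\le\int\vartheta\,\theta^n
=\int\vartheta\,\theta_r^n+\frac1d\int(v_r-v)(\ddc\psi_2-\ddc\psi_1)\wedge R .
\]
Let $G=\{u\le\Phi-s-d\}\Subset D$. Off $G$, both $\ddc\psi_1\wedge R$ and $\ddc\psi_2\wedge R$ equal $\ddc u\wedge R$. By Stokes' theorem, $\ddc\psi_2\wedge R$ and $\ddc u\wedge R$ therefore have the same mass on $G$. So the last term is at most $\frac{\varpi(r)}d\int_G\ddc u\wedge R$.

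Now put $\Phi'=\phi+\frac\eta2(v+v_r)$ and $G'=\{u<\Phi'-s-d/2\}$. Since $\Phi\le\Phi'\le\Phi+d/2$, we have $G\subset G'\subset D_s$. Also
$R\le(\theta+\theta_r)^{n-1}\le(2/\eta)^{n-1}(\ddc\Phi')^{n-1}$.
Applying the comparison principle $n-1$ times,
\[
\int_{G'}\ddc u\wedge(\ddc\Phi')^{n-1}\le\int_{G'}(\ddc u)^n\le m(s).
\]
This proves \eqref{eq:rec}.

Set
\[
r_k=\exp(-2^{k/2}),\qquad d_k=2^{-k}+2\cdot4^n(2/\eta)^{n-1}\varpi(r_k).
\]
If $m(s)\le4^{-nk}$ and $k$ is large, then \eqref{eq:vol} and \eqref{eq:rec} give
\[
m(s+2d_k)\le C\exp(2n2^{k/2}-c2^k)+\tfrac12\,4^{-n(k+1)}\le4^{-n(k+1)}.
\]
By \eqref{eq:series}, we may fix a large $k_0$ with $2\sum_{k\ge k_0}d_k\le\eps/2$. Take $\delta=4^{-nk_0}$. Iterating from $s=0$, we find $m(\eps/2)=0$. By \eqref{eq:vol}, $u\ge\Phi-\eps/2$ almost everywhere, hence everywhere. Finally, $\Phi\ge\phi-\eps/2$.
\end{proof}

\subsection{Continuity of solutions}

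\begin{proof}[Proof of Theorem \ref{thm:main}, \textup{(1)}$\Rightarrow$\textup{(2)}]
Add to $v$ the continuous maximal psh function with boundary values $g$. Then (T3) gives a bounded solution $u$, which is continuous at every boundary point.

Fix $\eps>0$. For small $\sigma$ and $r<\sigma$, the mollification $u_r$ is defined on $D=\{\dist(\cdot,\partial\Omega)>\sigma\}$, and $u_r\le u+\eps$ within distance $\sigma$ of $\partial D$. Thus $\{u<u_r-\eps\}\Subset D$. The $\mu$-measure of this set tends to zero, because $u_r\downarrow u$. By Proposition \ref{prop:stab}, $u_r-2\eps\le u\le u_r$ on $D$ for small $r$. Hence $u$ is continuous.
\end{proof}

On $X$, fix a K\"ahler form $\chi$ and $v\in\PSH(X,K\rho)$ with $[v]_\varpi\le1$. Put $\mu_v=(K\rho+\ddc v)^n$.

\begin{lem}\label{lem:glue}
For every $\Lambda\ge1$ there is $\delta(\Lambda)>0$, depending also on $(X,\rho,\chi,K,\varpi)$, with the following property. If $E$ is Borel and $\mu_v(E)\le\delta(\Lambda)$, then some $\psi\in\PSH(X,\chi)$ satisfies
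\[
-1\le\psi\le0,\qquad(\chi+\ddc\psi)^n\ge\Lambda^n1_E\,\mu_v .
\]
\end{lem}

\begin{proof}
Choose concentric coordinate balls $B_i'\Subset B_i\Subset B_i''$, $1\le i\le N$, such that the $B_i'$ cover $X$. Choose $g_i\in C_c^\infty(B_i,[0,1])$ equal to $1$ on $B_i'$, and $\eps\le1/3$ with $3\eps\,\ddc g_i\ge-\chi$ for all $i$.

On $B_i''$, the measure $\nu_i=(N\Lambda)^n1_{E\cap B_i'}\mu_v$ is dominated by the Monge--Amp\`ere measure of a psh function with modulus $C\varpi$. It has compact support in $B_i$, so (T3) gives a bounded $\psi_i\in\PSH(B_i)$ with zero boundary values and $(\ddc\psi_i)^n=\nu_i$. If $\mu_v(E)$ is small, Proposition \ref{prop:stab} with $\phi=-\eps$ gives $\psi_i\ge-2\eps$.

The function $\tilde\psi_i=\max(\psi_i+3\eps g_i,0)$, extended by zero, is $\chi$-psh and takes values in $[0,1]$. It equals $\psi_i+3\eps$ on $B_i'$. Take $\psi=\frac1N\sum_i\tilde\psi_i-1$.
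\end{proof}

\begin{thm}\label{thm:compact}
If $\varphi\in\mathcal E(X,\chi)$ and $(\chi+\ddc\varphi)^n\le\mu_v$, then $\varphi$ is continuous and $\osc\varphi\le C(X,\rho,\chi,K,\varpi)$.
\end{thm}

\begin{proof}
Let $0<\eps<1$, let $\phi\in\PSH(X,\chi)$ be bounded, and put $E=\{\varphi<(1-\eps)\phi\}$. We claim that
\begin{equation}\label{eq:claim}
\mu_v(E)\le\delta(2/\eps)\quad\Longrightarrow\quad\varphi\ge(1-\eps)\phi-\eps .
\end{equation}
Take $\psi$ from Lemma \ref{lem:glue}, and set $G=\{\varphi<(1-\eps)\phi+\frac\eps2\psi\}\subset E$. The comparison principle gives
\[
(\eps/2)^n\int_G\chi^n+\mu_v(G)\le\int_G(\chi+\ddc\varphi)^n\le\mu_v(G).
\]
So $G$ has measure zero, and \eqref{eq:claim} follows.

Normalize $\sup\varphi=0$. By (T5), $\mu_v(\varphi<-t)\le C/t$. Taking $\eps=1/2$ and $\phi=-2t$ with $t$ large, we obtain $\varphi\ge-M$ with $M$ controlled.

Next, let $\varphi_j\le1$ be smooth $\chi$-psh functions decreasing to $\varphi$. Choose $\phi=\varphi_j-\eps(M+1)/(1-\eps)$. Then $E\subset\{\varphi<\varphi_j-\eps\}$, whose $\mu_v$-measure tends to zero. By \eqref{eq:claim}, $0\le\varphi_j-\varphi\le(M+3)\eps$ for large $j$. Thus $\varphi$ is continuous.
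\end{proof}

Together with (T5), this proves (1)$\Rightarrow$(3) in Theorem \ref{thm:main}. The implication (3)$\Rightarrow$(4) is trivial.

\subsection{Consequences for $\mathcal D$-subsolutions}

\begin{proof}[Proof of the estimate in Theorem \ref{thm:Dsub}]
Let $\varphi$ be the largest $\chi$-psh function below $u$. By \cite{Tos}, $\varphi\in C^{1,1}(X)$. On the contact set $\{\varphi=u\}$ we have $\chi+\ddc u\ge0$, and
\[
(\chi+\ddc\varphi)^n=1_{\{\varphi=u\}}(\chi+\ddc u)^n .
\]
The $\mathcal D$-subsolution condition with $P=\chi+\ddc u$ bounds this measure by $1_{\{\varphi=u\}}e^\gamma\rho^n$. Theorem \ref{thm:compact} then bounds $\osc\varphi$. Moreover,
\[
-\sup_X\varphi\cdot\int_X\chi^n\le\int_X(-\varphi)(\chi+\ddc\varphi)^n\le\int_X(-u)e^\gamma\rho^n .
\]
Since $\varphi\le u\le0$, the estimate follows. If $\omega+\ddc u\ge-b\rho$, then (T5) bounds the last integral.
\end{proof}

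\section{Covering surfaces and clocks}\label{sec:clocks}

In Sections \ref{sec:clocks} and \ref{sec:thin}, the modulus $\varpi$ violates \eqref{D}. The letters $c,C$ denote positive constants depending at most on $n$. For a function of one complex variable, $\partial\bar\partial$ stands for $\partial_z\partial_{\bar z}$.

\subsection{The coarse clock}

Put $z_0=(1+i)/3$. For $d=2^{-k}\le1$, let $\LL_d=d(\mathbb Z+i\mathbb Z)$, so that $\dist(z_0,\LL_d)=d\sqrt2/3$. Let $f_d:\D\to\C\setminus\LL_d$ be a universal covering with $f_d(0)=z_0$. Define the hyperbolic density $\lambda_d$ by $\lambda_d(f_d(\xi))|f_d'(\xi)|=(1-|\xi|^2)^{-1}$.

We have $\lambda_d(z)=\lambda_1(z/d)/d$. The function $\lambda_1$ is periodic and bounded below by a positive constant. Near $0$ it equals $|g'|/(2|g|\log|1/g|)$, where $g$ is a holomorphic coordinate with $g(0)=0$. In particular $\lambda_1^2$ is locally integrable.

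We will use finitely many lattices at a time. Let $Y$ be the universal cover of the complement of the finest one, with a base point over $z_0$. Points of $Y$ are written $\hz$, and the projection $z$ serves as a local coordinate. Let $z_t$ be planar Brownian motion from $z_0$ with generator $\partial\bar\partial$. It avoids the lattices, so it lifts to a path $\hz_t$ in $Y$.

Let $\xi_d:Y\to\D$ be the lift of $z$ through $f_d$ that vanishes at the base point. The \emph{coarse clock} is
\[
c_d=-\frac2\pi\,d^2\log(1-|\xi_d|^2).
\]

\begin{lem}\label{lem:clock}
\textup{(a)} For all $t\ge0$ and $\eps>0$,
\[
\E\lambda_d(z_t)^2\le Cd^{-2},\qquad \PP\bigl(\dist(z_t,\LL_d)<\eps d\bigr)\le C\eps^2 .
\]
\textup{(b)} Let $d$ be small and $T_1>0$. Outside an event of probability $CT_1d$, for all $t\le T_1$,
\[
c_d(\hz_t)\le t+\sqrt d,\qquad\text{and}\qquad c_d(\hz_t)\ge t-\sqrt d\ \text{ if }\dist(z_t,\LL_d)\ge d^{3/2}.
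\]
\end{lem}

\begin{proof}
The process $z_t/d$ starts at distance $\sqrt2/3$ from $\LL_1$. Its law modulo $\LL_1$ therefore has a density on $\{|z|\le1/4\}$ that is bounded independently of $t$. This gives (a).

Let $G$ be a Green function of $\C/\LL_1$. Thus $G-\log|z|$ is smooth near $0$, and $\partial\bar\partial G=-\pi/2$ off the lattice. The periodic function $\psi=\frac2\pi(\log\lambda_1+G)$ satisfies $\partial\bar\partial\psi=\frac2\pi\lambda_1^2-1$ off the lattice. Near $0$ it differs from $-\frac2\pi\log\log|1/g|$ by a smooth function. Hence $\psi\le C$, $|\nabla\psi|\le C\lambda_1$, and $\psi\ge-C\log(1/d)$ at distance at least $\sqrt d$ from $\LL_1$.

On $Y$, the function $H=c_d-d^2\psi(z/d)$ satisfies $\partial\bar\partial H=1$ and $|\nabla H|\le Cd^2\lambda_d$. By It\^o's formula and (a), $M_t=H(\hz_t)-H(\hz_0)-t$ is a martingale with $\E M_t^2\le Cd^2t$. Doob's inequality gives $\PP(\sup_{t\le T_1}|M_t|>\sqrt d/2)\le CT_1d$, and (b) follows.
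\end{proof}

\subsection{Windows and the fine clock}

Fix $T_0>0$ and $K\ge1$. For each positive integer $b$, put
\[
d_b=2^{-b},\qquad P_b=\exp(K16^b),\qquad \delta_b=\exp(-P_b^{15}).
\]
Let $e_b$ be the largest power of $2$ with $e_b^2\le\min\{16^{-b},\varpi(\delta_b)\}$, and set $g_b=16^be_b^2\le1$. The sequence $e_b$ is nonincreasing, and $e_b\le d_b^2$. By \eqref{eq:series}, $\sum g_b=\infty$. This is the only place where the failure of \eqref{D} is used.

Given a large integer $b_0$, choose a finite set
\[
\cB\subset\{b\ge b_0:g_b\ge b^{-2}\}\quad\text{with}\quad T_0\le\sum_{b\in\cB}g_b\le T_0+1 .
\]
From now on, the indices $a,b$ range over $\cB$, and $o(1)$ refers to $b_0\to\infty$ with all other data fixed. Put $t_b=\sum_{a>b}g_a$. The \emph{windows} $I_b=[t_b,t_b+g_b)$ are disjoint and cover $[0,T_0)$. Larger indices come earlier in time.

Write $\xi_b=\xi_{d_b}$ and $c_b=c_{d_b}$, and view $c_b$ also as a function on $\D$. We add punctures only on those sheets where the coarse clock has reached $I_b$:
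\[
E_b=\{\xi\in\D: f_{d_b}(\xi)\in\LL_{e_b},\ c_b(\xi)\ge t_b\}.
\]
This set is closed and discrete in $\D$. Let $\pi_b:\D\to\D\setminus E_b$ be a universal covering with $\pi_b(0)=0$. Let $\zeta_b:Y\to\D$ be the lift of $\xi_b$ that vanishes at the base point, and put $\lambda_b^*=|\zeta_b'|/(1-|\zeta_b|^2)$.

As a multivalued function of $z$, $\zeta_b$ continues along every path in $\C\setminus\LL_{e_b}$. Each branch is a local inverse of $f_{d_b}\circ\pi_b$. Hence the branches are univalent on discs missing $\LL_{e_b}$, and distinct branches on such a disc have disjoint images. The Schwarz lemma gives
\begin{equation}\label{eq:schwarz}
c\le\lambda_{d_b}\le\lambda_b^*\le\lambda_{e_b},\qquad\text{and}\qquad\lambda_b^*\le2\lambda_{d_b}\ \text{ where }c_b\le t_b-d_b^2 .
\end{equation}
For the last bound, compare $\D\setminus E_b$ with the disc $\{c_b<t_b\}$.

\begin{defn}
A point $\hz\in Y$ is \emph{$b$-good} if
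\begin{enumerate}[label=\textup{(G\arabic*)}]
\item $\dist(z,\LL_{d_b})\ge d_b^{3/2}$, and $\dist(z,\LL_{e_a})\ge d_ae_a$ for $a\le b$;
\item $c_b(\hz)\ge t_b+\sqrt{d_b}$, and $c_a(\hz)\le t_a-\sqrt{d_a}$ for $a<b$;
\item $1-|\zeta_a(\hz)|^2\ge1/P_a$ for $a\le b$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:good}
We have
\[
\sum_b\int_{I_b}\PP(\hz_t\text{ is not $b$-good})\,dt\le C(T_0+1)/K+o(1).
\]
\end{lem}

\begin{proof}
Discard the times within $2\sqrt{d_a}$ of some $t_a$. Their total length is $o(1)$. A remaining time $t\in I_b$ satisfies $t\ge t_b+2\sqrt{d_b}$, and $t\le t_a-2\sqrt{d_a}$ for all $a<b$. By Lemma \ref{lem:clock}, (G1) and (G2) hold at $\hz_t$ with probability $1-o(1)$, uniformly in $t$.

Let $\sigma_a$ be the infimum of the times $s$ with $c_a(\hz_s)>s+\sqrt{d_a}$. With probability $1-o(1)$, every $\sigma_a$ is at least $T_0+1$. The function $R_a=-\log(1-|\zeta_a|^2)\ge0$ satisfies $\partial\bar\partial R_a=(\lambda_a^*)^2$. For $s<\min\{\sigma_a,t_a-2\sqrt{d_a}\}$, the last bound in \eqref{eq:schwarz} applies at $\hz_s$. By Lemma \ref{lem:clock}(a),
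\[
\E R_a(\hz_{t\wedge\sigma_a})\le\E\int_0^{t\wedge\sigma_a}\lambda_a^*(\hz_s)^2ds
\le Ct\,4^a+C\bigl(t-t_a+2\sqrt{d_a}\bigr)_+e_a^{-2}.
\]
The last term vanishes for $a<b$. For $a=b$, it is at most $Cg_be_b^{-2}=C16^b$. Condition (G3) says that $R_a\le K16^a$ for $a\le b$. By Markov's inequality, it fails with probability at most $C/K+o(1)$.
\end{proof}

\subsection{Cells}

A \emph{$b$-disc} is a disc $\Delta$ of radius $e_b/4$ centered at the center of a square of $\LL_{e_b}$. The $b$-discs are disjoint, and $2\Delta$ misses $\LL_{e_a}$ for all $a\le b$. Let $\Gamma_b$ be the union of the concentric discs $\frac12\Delta$. It is periodic, with density $\pi/64$.

Fix a bounded open set $S'\subset\C$. If $\hz$ is $b$-good and $z\in\Gamma_b\cap S'$, then the germs at $\hz$ of the functions $\zeta_a$, $a\le b$, extend to branches on $2\Delta$, where $\Delta$ is the $b$-disc containing $z$. We call the resulting tuple $Q=(\Delta,(\zeta_a^Q)_{a\le b})$ a \emph{cell of level $b$}. It \emph{lies over} each point of $\Delta$. Put
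\[
\eta_a=\exp(-P_a),\qquad \phi_b=\Bigl(\sum_{a\le b}\eta_a\zeta_a,0,\dots,0\Bigr):Y\to\C^{n-1},
\]
and let $\phi_Q$ be the branch of $\phi_b$ on $\Delta$ determined by $Q$.

\begin{lem}\label{lem:cells}
The following hold for $b_0$ large.
\begin{enumerate}[label=\textup{(\alph*)}]
\item At most $P_b^5$ cells of level $b$ lie over a given point, and $|\phi_Q|+|\phi_Q'|=o(1)$ uniformly in $Q$.
\item Given $(z,y)\in\C\times\C^{n-1}$, at most one cell $Q$ over $z$ satisfies $|y-\phi_Q(z)|\le\eta_b^2$, where $b$ denotes the level of $Q$.
\item At a $b$-good point with $z\in\Gamma_b$, we have $c/e_b\le\lambda_b^*\le C/e_b$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Q$ have level $b$ and lie over $z$, and let $a\le b$. By the Schwarz--Pick lemma on $2\Delta$, the functions $1-|\zeta_a^Q|^2$ and $1-|\pi_a\circ\zeta_a^Q|^2$ vary by at most a factor $C$ on $\Delta$. In particular, the branch of $c_a$ varies by at most $Cd_a^2$.

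Since $\dist(z,\LL_{e_a})\ge e_b/4$ and $\Delta$ contains a point satisfying (G1), we have
$\dist(z,\LL_{e_a})\ge d_ae_a/3\ge8^{-a}/(3a)$.
Cauchy's estimate, (G3) and \eqref{eq:schwarz} give $c/P_a\le|(\zeta_a^Q)'(z)|\le P_a$. By Koebe's one-quarter theorem,
\begin{equation}\label{eq:sep}
|\zeta_a^Q(z)-\tilde\zeta_a(z)|\ge P_a^{-2}\quad\text{for every other branch }\tilde\zeta_a\text{ of }\zeta_a\text{ at }z .
\end{equation}
So there are at most $\prod_{a\le b}9P_a^4\le P_b^5$ cells of level $b$ over $z$. This proves (a).

Suppose that two distinct cells $Q,Q'$, of levels $b\le b'$, satisfy the inequality in (b). We claim that their branches differ for some $a\le b$. This is clear if $b=b'$. If $b<b'$, then (G2) shows that $c_b>t_b$ on the branch of $Q$, while $c_b<t_b$ on the branch of $Q'$. So the branches of $\zeta_b$ differ.

Let $a$ be the first index at which the branches differ. By \eqref{eq:sep},
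\[
|\phi_Q(z)-\phi_{Q'}(z)|\ge\eta_aP_a^{-2}-2\sum_{a'>a}\eta_{a'}>2\eta_a^2\ge\eta_b^2+\eta_{b'}^2 .
\]
This contradiction proves (b).

The upper bound in (c) follows from \eqref{eq:schwarz}. For the lower bound, let $\xi$ be the branch of $\xi_b$ at $\hz$. It is univalent on the disc of radius $d_b^{3/2}$ about $z$. Let $z_1,z_2$ be adjacent corners of the square of $\LL_{e_b}$ containing $z$. They lie within $e_b\le d_b^2$ of $z$, so (G2) and Schwarz--Pick give $\xi(z_1),\xi(z_2)\in E_b$. By Koebe's distortion theorem, the mutual distances of $\xi(z),\xi(z_1),\xi(z_2)$ are comparable to $e_b|\xi'(z)|$. The hyperbolic density of $\D\setminus E_b$ at $\xi(z)$ dominates that of $\C\setminus\{\xi(z_1),\xi(z_2)\}$, which is at least $c/(e_b|\xi'(z)|)$.
\end{proof}

\section{Large oscillation in thin neighborhoods of a curve}\label{sec:thin}

We use coordinates $(z,y)\in\C\times\C^{n-1}$. Let $B_r\subset\C^{n-1}$ be the ball of radius $r$ about $0$, and put $\beta=i\,dz\wedge d\bar z$. The point of the next result is that $c_n$ does not depend on $r$.

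\begin{prop}\label{prop:trap}
Suppose that $n\ge2$ and that $\varpi$ violates \eqref{D}. Let $S\Subset\C$ be a smoothly bounded domain, $0<r\le1/4$, and $D=S\times B_r$. Let $h\in C^\infty(\overline D)$ satisfy $\ddc h>0$ on $\overline D$ and $h(\cdot,0)=0$ on $\partial S$. Put $T=-\min_Sh(\cdot,0)$.

Then there are $w\in C_c^\infty(D)$ and a finite absolutely continuous measure $\nu$ on $D$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\ddc(h+w)>0$ and $[w]_\varpi\le1$;
\item $\nu(D)\ge c_nT$, where $c_n\in(0,1)$ depends only on $n$;
\item if $U$ is bounded and psh on $D$, $F\subset D$ is Borel, and
$(\ddc U)^n\ge1_F(\ddc(h+w))^n$, then $\osc_DU\ge\nu(F)$.
\end{enumerate}
\end{prop}

Applying the proposition to small multiples of $\varpi$, we can make $[w]_\varpi$ and $\|w\|_\infty$ as small as we wish.

\subsection{Choice of parameters}

Translate so that the minimum of $h(\cdot,0)$ is attained at $z_0$. Put $\kappa(z)=h_{z\bar z}(z,0)>0$. By It\^o's formula, there are an open set $S'\Subset S$ containing $z_0$ and a time $T_0$ such that
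\[
\E\int_0^{T_0\wedge\tau}\kappa(z_t)\,dt\ge T/2,
\]
where $\tau$ is the exit time from $S'$. We apply Section \ref{sec:clocks} with this $S'$ and $T_0$.

For $t>0$, the law of $z_t$ on $\{t<\tau\}$ has an integrable density that does not depend on $b_0$. The period of $\Gamma_b$ tends to zero. Hence
\[
\E[\kappa(z_t)1_{\{t<\tau\}}1_{\Gamma_b}(z_t)]\longrightarrow\frac\pi{64}\,\E[\kappa(z_t)1_{\{t<\tau\}}]\qquad(b\to\infty).
\]
Let $\mathcal G_{b,t}$ be the event that $t<\tau$, $z_t\in\Gamma_b$ and $\hz_t$ is $b$-good. By dominated convergence and Lemma \ref{lem:good}, we can fix $K$ so that, for all large $b_0$,
\begin{equation}\label{eq:time}
\sum_b\int_{I_b}\E\bigl[\kappa(z_t)1_{\mathcal G_{b,t}}\bigr]\,dt\ge T/100 .
\end{equation}

\subsection{The perturbation}

We first increase the curvature normal to the curve. Let $\vartheta_0\in C_c^\infty(D,[0,1])$ equal $1$ near $\overline{S'}\times\{0\}$, and set
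\[
w_0=\vartheta_0\sqrt\eps\,(|y|^2+\eps^2)^{1/2}.
\]
Then $\|w_0\|_{C^1}=O(\sqrt\eps)$ and $\ddc w_0\ge-O(\sqrt\eps)\,\ddc h$. Near $\overline{S'}\times\overline B_\eps$, we have $\ddc w_0\ge c\,\eps^{-1/2}\ddc|y|^2$. We may therefore fix $\eps$ so small that $[w_0]_\varpi\le1/2$, $\ddc(h+w_0)\ge\frac12\ddc h$ on $D$, and
\begin{equation}\label{eq:w0}
\ddc(h+w_0)\ge\tfrac12\ddc h+\tfrac14\kappa\beta\quad\text{near }\overline{S'}\times\overline B_\eps .
\end{equation}
For large $b_0$, the neighborhood in \eqref{eq:w0} contains $\Delta\times\overline B_\eps$ for the disc $\Delta$ of every cell.

On $Y$, define the \emph{depth}
\[
\cL_b=P_b^{13}+P_b^{14}(1-|\zeta_b|^2)^{1/2}\in[P_b^{13},2P_b^{14}].
\]
We have
\[
\partial\bar\partial(1-|\zeta_b|^2)^{1/2}=-\tfrac14(2-|\zeta_b|^2)(1-|\zeta_b|^2)^{1/2}(\lambda_b^*)^2,
\]
so $\cL_b$ is superharmonic. At $b$-good points with $z\in\Gamma_b$, condition (G3) and Lemma \ref{lem:cells}(c) give
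\begin{equation}\label{eq:depth}
|\partial\cL_b|\le C\cL_b/e_b,\qquad-\partial\bar\partial\cL_b\ge c\,\cL_b/e_b^2 .
\end{equation}

Let $Q$ be a cell of level $b$ whose disc $\Delta$ has center $m$. Let $L_Q$ be the supremum over $\Delta$ of its branch of $\cL_b$. By Schwarz--Pick, this branch is at least $cL_Q$ on $\Delta$. Fix $\vartheta_1\in C_c^\infty(\{|z|<1/4\},[0,1])$ equal to $1$ on $\{|z|\le1/8\}$. For a small absolute constant $c_0$, define on $\Delta\times B_r$
\begin{gather*}
\alpha_Q=\sqrt{c_0\kappa(m)}\;e_b\,\vartheta_1\Bigl(\frac{z-m}{e_b}\Bigr),\\
q_Q=-\frac1{L_Q}\log\bigl(|y-\phi_Q(z)|^2+e^{-4L_Q}\bigr),\qquad W_Q=-\alpha_Q^2\sqrt{q_Q}.
\end{gather*}
Extend $W_Q$ by zero. The function $-q_Q$ is psh, and $1/L_Q\le q_Q\le4$. If $|y-\phi_Q(z)|>\eta_b^2$, then $q_Q\le4P_b^{-12}$. Lemma \ref{lem:cells}(a),(b) thus gives the basic overlap bound
\begin{equation}\label{eq:overlap}
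\sum_{Q\text{ over }z}\sqrt{q_Q(z,y)}\le2+\sum_b2P_b^{-1}\le3 .
\end{equation}

Dropping the index $Q$, we compute
\[
\ddc W=-\sqrt q\,\ddc\alpha^2-\frac\alpha{\sqrt q}\bigl(i\partial\alpha\wedge\bar\partial q+i\partial q\wedge\bar\partial\alpha\bigr)
+\alpha^2\Bigl(\frac{\ddc(-q)}{2q^{1/2}}+\frac{i\partial q\wedge\bar\partial q}{4q^{3/2}}\Bigr).
\]
By Cauchy--Schwarz, the middle term is at least
\[
-8\sqrt q\,i\partial\alpha\wedge\bar\partial\alpha-\frac{\alpha^2}{8q^{3/2}}\,i\partial q\wedge\bar\partial q .
\]
Since $\kappa(m)$ is comparable to $\kappa$ on $\Delta$, it follows that
\begin{equation}\label{eq:hess}
\ddc W_Q\ge-Cc_0\sqrt{q_Q}\,\kappa\beta+N_Q,\qquad
N_Q:=\alpha_Q^2\Bigl(\frac{\ddc(-q_Q)}{2q_Q^{1/2}}+\frac{i\partial q_Q\wedge\bar\partial q_Q}{8q_Q^{3/2}}\Bigr)\ge0 .
\end{equation}
Fix $c_0$ so that $3Cc_0\le1/8$.

Choose $\vartheta_2\in C_c^\infty(B_\eps,[0,1])$ equal to $1$ on $B_{\eps/2}$, and set
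\[
w_1=\vartheta_2(y)\sum_QW_Q,\qquad w=w_0+w_1 .
\]
The sum is finite. Where $|y|\ge\eps/2$, both $W_Q$ and its gradient are $O(L_Q^{-1/2})$, uniformly in $b_0$. Since $\sum_bP_b^5P_b^{-13/2}=o(1)$, the derivatives of $\vartheta_2$ contribute only $o(1)$ to $\ddc w_1$. By \eqref{eq:w0}, \eqref{eq:overlap} and \eqref{eq:hess}, for $b_0$ large we obtain $\ddc(h+w)>0$ on $D$, and for each cell $Q$,
\begin{equation}\label{eq:lower}
\ddc(h+w)\ge\tfrac18\kappa\beta+N_Q\quad\text{on }\Delta\times B_{\eps/2}.
\end{equation}

We now estimate the modulus. Let $w^{(b)}$ be the part of $w_1$ coming from cells of level $b$. By \eqref{eq:overlap} and the monotonicity of $e_b$,
\[
\sum_{b\ge b_1}|w^{(b)}|\le C(\sup\kappa)\,e_{b_1}^2\le C(\sup\kappa)\,\varpi(\delta_{b_1}).
\]
Also, for $b_0$ large,
\[
\|\nabla w^{(b)}\|_\infty\le O\bigl(P_b^5\exp(4P_b^{14})\bigr)\le2^{-b}e_b^2/\delta_b\le2^{-b}\varpi(\delta_b)/\delta_b .
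\]
For two points at distance $t$, use the first estimate for the levels with $\delta_b<t$. For the other levels, use the second estimate together with $\varpi(\delta_b)/\delta_b\le\varpi(t)/t$. This gives $[w_1]_\varpi\le1+C\sup\kappa$, a bound that does not depend on $\varpi$. Carrying out the construction of $w_1$ with a small multiple of $\varpi$, we arrange $[w_1]_\varpi\le1/2$. This proves (i).

\subsection{The oscillation estimate}

Suppose first that $U$ is smooth and psh near $\overline{S'}\times\overline B_\eps$, and take oscillations over that set. Define $g\ge0$ by $(\ddc U)^n=g^n(\ddc(h+w))^n$.

For $\hz$ over $S'$ and $s\le-P_b^{13}/2$, let $U_b(\hz,s)$ and $\langle g\rangle_b(\hz,s)$ be the means of $U$ and $g$ over the sphere
\[
\{(z,\phi_b(\hz)+y):|y|^2=e^s\}.
\]
The function $U_b(\hz,\log|y|^2)$ is psh. Hence $\partial_sU_b\ge0$, and the Hermitian matrix with diagonal entries $\partial\bar\partial U_b$, $\partial_s^2U_b$ and off-diagonal entry $\partial\partial_sU_b$ is nonnegative. Define
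\[
\Psi_b(\hz)=\frac23\int_{1/2}^2U_b\bigl(\hz,-\sigma\cL_b(\hz)\bigr)\,d\sigma .
\]

\begin{lem}\label{lem:Psi}
The function $\Psi_b$ is subharmonic. At $b$-good points with $z\in\Gamma_b\cap S'$,
\[
\partial\bar\partial\Psi_b\ge c\,\kappa(z)\int_1^2\langle g\rangle_b\bigl(\hz,-\sigma\cL_b(\hz)\bigr)\,d\sigma .
\]
\end{lem}

\begin{proof}
We drop the index $b$ from $U_b$ and $\cL_b$, and evaluate the derivatives of $U$ at $s=-\sigma\cL$. Then
\begin{gather*}
\partial\bar\partial\Psi_b=\frac23\int_{1/2}^2\bigl(H+\sigma U_s\,(-\cL_{z\bar z})\bigr)\,d\sigma,\\
H:=U_{z\bar z}-2\sigma\operatorname{Re}(U_{zs}\cL_{\bar z})+\sigma^2U_{ss}|\cL_z|^2\ge0 .
\end{gather*}
So $\Psi_b$ is subharmonic. Positivity of the matrix also gives $U_{z\bar z}\le2H+2\sigma^2U_{ss}|\cL_z|^2$. Since $U_s$ is nonnegative and increasing in $s$,
\[
\int_1^2\cL^2U_{ss}\,d\sigma\le\cL\,U_s|_{\sigma=1}\le2\int_{1/2}^1\cL\,U_s\,d\sigma .
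\]
At the points in question, \eqref{eq:depth} now yields
\begin{equation}\label{eq:trace}
\int_1^2\bigl(e_b^2U_{z\bar z}+s^2U_{ss}+(n-2)|s|U_s\bigr)\,d\sigma\le Ce_b^2\,\partial\bar\partial\Psi_b .
\end{equation}

Such a point determines a cell $Q$. Use local coordinates $(z,y)$ in which $y$ is the displacement from $\phi_Q(z)$, and put $s=\log|y|^2$. Consider the positive form
\[
\Theta=e_b^{-2}\beta+\frac{\ddc s}{|s|}+\frac{i\partial s\wedge\bar\partial s}{s^2}.
\]
It is invariant under unitary rotations of $y$. The integrand in \eqref{eq:trace} is therefore the spherical mean of the $\Theta$-trace of $\ddc U$, where $U$ is the original function.

For $1\le\sigma\le2$, we have $cL_Q\le|s|\le2L_Q$. Thus $e^{-4L_Q}\le|y|^2$, and $q_Q$ is bounded above and below by positive constants. Also $\alpha_Q^2\ge c\kappa e_b^2$. By \eqref{eq:lower}, $\ddc(h+w)\ge c\kappa e_b^2\Theta$. The arithmetic--geometric mean inequality gives $\tr_\Theta\ddc U\ge c\kappa e_b^2g$. Together with \eqref{eq:trace}, this proves the lemma.
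\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trap}, \textup{(ii)} and \textup{(iii)}]
Let $b'>b$ be consecutive elements of $\cB$, so that $I_{b'}$ ends at $t_b$. The spheres that define $\Psi_{b'}$ lie within $2\exp(-P_b^{16})$ of $\phi_b$. Those that define $\Psi_b$ are centered at $\phi_b$ and have radius at least $\exp(-2P_b^{14})$. Poisson's formula for the subharmonic function $U(z,\cdot)$ gives
\[
\Psi_{b'}\le\Psi_b+P_b^{-1}\osc U .
\]
Apply It\^o's formula to the bounded subharmonic function $\Psi_b$ on each window, stopped at $\tau$, and add:
\[
\sum_b\E\int_{I_b}1_{\{t<\tau\}}\,\partial\bar\partial\Psi_b(\hz_t)\,dt\le\Bigl(1+\sum_bP_b^{-1}\Bigr)\osc U\le2\osc U .
\]
By Lemma \ref{lem:Psi}, we get $\osc U\ge\int g\,d\nu$, where $\nu$ is defined by
\[
\int g\,d\nu=\frac c2\sum_b\E\int_{I_b}1_{\mathcal G_{b,t}}\,\kappa(z_t)\int_1^2\langle g\rangle_b\bigl(\hz_t,-\sigma\cL_b(\hz_t)\bigr)\,d\sigma\,dt .
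\]
The measure $\nu$ does not depend on $U$, and \eqref{eq:time} gives (ii). It is absolutely continuous, because $z_t$ has a density and, given $\hz_t$, so does the normal variable.

For a general $U$ as in (iii), apply this inequality to the mollifications $U_j$. By (T4), the corresponding functions $g_j$ satisfy $\liminf g_j\ge1_F$ almost everywhere. Fatou's lemma gives $\osc_DU\ge\nu(F)$.
\end{proof}

\section{Examples and applications}\label{sec:examples}

In the first two subsections, $n\ge2$ and $\varpi$ violates \eqref{D}.

\subsection{A discontinuous solution on a domain}

\begin{proof}[Proof of Theorem \ref{thm:main}, \textup{(2)}$\Rightarrow$\textup{(1)}]
Let $h$ be a smooth strictly psh defining function of $\Omega$. We may assume that $\overline S\times\overline B_{r_0}\subset\Omega$, where $S$ is a disc and $r_0\le1/4$. Choose distinct points $a_j\in B_{r_0/2}\setminus\{0\}$ tending to $0$.

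Subtract from $h(z,a_j+y)$ the harmonic function of $z$ with boundary values $h(\cdot,a_j)|_{\partial S}$. The result satisfies the hypotheses of Proposition \ref{prop:trap}, with $T\ge T_*>0$ for all $j$. Put $\ell=c_nT_*$ and $R=\operatorname{diam}\Omega$.

Choose $\eps_j>0$ with $\sum_j\eps_j\log(R/|a_j|)\le\ell/2$. Then choose $r_j\to0$ so that the sets $D_j=S\times(a_j+B_{r_j})$ are disjoint and relatively compact in $\Omega$, and
\[
\eps_j\log(r_j/R)<\inf_\Omega h-1 .
\]
Take $w_j\in C_c^\infty(D_j)$ from Proposition \ref{prop:trap}, with $[w_j]_\varpi+\|w_j\|_\infty\le2^{-j}$. The function $v=h+\sum_jw_j$ is psh, equals $h$ near $\partial\Omega$, and satisfies $[v]_\varpi<\infty$. Put
\[
\mu=\sum_j1_{D_j}(\ddc v)^n\le(\ddc v)^n .
\]

Suppose that $u\in C(\overline\Omega)$ solves \eqref{eq:dirichlet} with $g=0$. Then $u\le0$, and Proposition \ref{prop:trap}(iii) gives $\inf_{D_j}u\le-\ell$ for every $j$. By continuity, $u\le-\ell$ at some point of $\overline S\times\{0\}$.

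On the other hand, the psh function
\[
\psi=\max\Bigl(v,\ \sum_j\eps_j\log\frac{|y-a_j|}R\Bigr)
\]
has zero boundary values and equals $v$ on each $D_j$. Thus $(\ddc\psi)^n\ge\mu$, and the comparison principle gives $u\ge\psi\ge-\ell/2$ on $\overline S\times\{0\}$. This is a contradiction.
\end{proof}

\subsection{An unbounded solution on a compact manifold}

We need embedded curves on which $T$ is large.

\begin{lem}\label{lem:long}
Let $\omega$ be a K\"ahler form on $X$, and let $M>0$. There are a smoothly bounded domain $S\Subset\C$, a radius $r>0$, a holomorphic embedding $\iota$ of a neighborhood of $\overline S\times\overline B_r$ into $X$, and $h\in C^\infty(\overline S\times\overline B_r)$ such that
\[
\ddc h=\iota^*\omega,\qquad h(\cdot,0)|_{\partial S}=0,\qquad\min_Sh(\cdot,0)\le-M .
\]
\end{lem}

\begin{proof}
By smoothing a logarithmic pole, we find a smooth $\omega$-psh function $\psi$ and a point $x$ with $\psi(x)\ge-1$ and $\min\psi\le-M-3$.

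The Poletsky--Rosay theorem \cite{Ros} says that the infimum of the boundary means of $\psi\circ f$, over holomorphic discs $f$ with a given center, is a psh function of the center. On $X$ this function is constant, and it is at most $\min\psi$. So some $f$, holomorphic near $\overline\D$, has $f(0)=x$ and boundary mean at most $-M-2$. Let $h_f$ solve $\ddc h_f=f^*\omega$ with zero boundary values. Since $h_f+\psi\circ f$ is subharmonic, $h_f(0)\le-M-1$.

We use the following fact. An embedded open Riemann surface in a complex manifold has a neighborhood biholomorphic to a neighborhood of the zero section of its normal bundle, and this bundle is trivial. This follows from the theorems of Siu and Docquier--Grauert; see \cite[Chapters 3 and 5]{For}.

Applied to the graph of $f$ in $\C\times X$, this gives a holomorphic submersion $\mathcal F$ from a neighborhood of $\overline\D\times\{0\}\subset\C^{n+1}$ to $X$, with $\mathcal F(\zeta,0)=f(\zeta)$. Consider the discs $\zeta\mapsto\mathcal F((\zeta,0)+p+\zeta p')$ with small $p,p'\in\C^{n+1}$. Their $1$-jets at one point, and their values at two distinct points, depend submersively on $(p,p')$. Since $n\ge2$, Sard's theorem shows that a generic such disc is an immersion with finitely many double points over $\overline\D$.

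Replace $f$ by such a disc, and shrink $\D$ slightly if necessary. Let $S$ be obtained by removing small closed discs around the preimages of the double points. Then $f$ embeds a neighborhood of $\overline S$. As the removed discs shrink, the potential of $f^*\omega$ on $S$ with zero boundary values converges to $h_f$ off their centers. We may therefore assume that its minimum is at most $-M$.

A tubular neighborhood provides $\iota$. The product of a planar domain and a ball is Stein and has trivial second cohomology, so $\iota^*\omega$ has a smooth potential. Subtracting a harmonic function of $z$ gives $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, \textup{(4)}$\Rightarrow$\textup{(1)}]
Put $\Lambda=6/c_n$ and $V=\int_X\rho^n$. We construct K\"ahler forms $\rho_j=\rho+\ddc v_j$ with $v_j=w_1+\dots+w_j$, starting from $\rho_0=\rho$.

Given $\rho_{j-1}$, Lemma \ref{lem:long} supplies $S_j$ and a potential $h_j$ of $\rho_{j-1}$, with $T_j:=-\min_{S_j}h_j(\cdot,0)\ge j$. Identify $D_j=S_j\times B_{r_j}$ with its image in $X$. The volume of $D_j$ tends to zero with $r_j$, and the measures $\nu_i$ obtained at earlier steps are absolutely continuous. We may therefore choose $r_j$ so that
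\[
\osc_{D_j}h_j\le2T_j,\qquad\int_{D_j}(\rho^n+\rho_{j-1}^n)\le\frac{2^{-j}V}{2\Lambda^n},\qquad
\nu_i(D_j)\le2^{-j}\nu_i(D_i)\quad(i<j).
\]
Proposition \ref{prop:trap} then gives $w_j$ and $\nu_j$. We arrange that $[w_j]_\varpi+\|w_j\|_\infty\le2^{-j}/\Lambda$ on $X$.

The limit $v=\lim v_j$ is $\rho$-psh, with $[v]_\varpi\le1$. Put $\mu_v=(\rho+\ddc v)^n$, $G=\bigcup_jD_j$, and $F_j=D_j\setminus\bigcup_{i>j}D_i$. For $k\ge j$, we have $\rho_k=\rho_j$ on $F_j$ and $\rho_k=\rho$ off $G$. Passing to the weak limit,
\[
\mu_v\ge1_{F_j}\rho_j^n,\qquad\mu_v\ge1_{X\setminus G}\,\rho^n .
\]
The second inequality and equality of the total masses give $\mu_v(G)\le\int_G\rho^n\le V/(2\Lambda^n)$. So there is a constant $a\in[1/2,1]$ for which
\[
\mu=(\Lambda^n1_G+a1_{X\setminus G})\,\mu_v
\]
has mass $V$. This measure satisfies the hypotheses of (4).

Suppose that $u$ is a bounded solution of \eqref{eq:compact}. On $D_j$, the function $U=(h_j+u-v_{j-1})/\Lambda$ is psh, and $(\ddc U)^n\ge1_{F_j}\rho_j^n$. Since $\nu_j(F_j)\ge\frac12\nu_j(D_j)$, Proposition \ref{prop:trap} gives
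\[
\osc_{D_j}(h_j+u-v_{j-1})\ge\tfrac12\Lambda c_nT_j=3T_j .
\]
Therefore $\osc u\ge T_j-2\ge j-2$ for every $j$, a contradiction.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

The construction also gives the last assertion of Theorem \ref{thm:Dsub}. By Stokes' theorem, $\int_{D_j}\rho_j^n=\int_{D_j}\rho_{j-1}^n$. So we can choose smooth functions $0<f_j\le\Lambda^n$, equal to $\Lambda^n$ on $D_j$, with $\int_Xf_j\rho_j^n=V$. Let $u_j$ be Yau's solution of $(\rho+\ddc u_j)^n=f_j\rho_j^n$ with $\sup u_j=0$. The hypotheses of Theorem \ref{thm:Dsub} other than \eqref{D} hold with
\[
\omega=\chi=\rho,\qquad e^\gamma\rho^n=f_j\rho_j^n,\qquad K=\Lambda,\qquad v=\Lambda v_j,
\]
and the weighted integrals are bounded by (T5). However, $\osc u_j\ge j-2$.

\subsection{Green functions}

Uniform bounds for Green functions of K\"ahler metrics were obtained under integral assumptions on the volume form by Guo--Phong--Sturm \cite{GPS} and Guedj--T\^o \cite{GT}. Combining their method with Section \ref{sec:positive}, we need only the modulus of the potential. Write $\Delta_\omega=\tr_\omega\ddc$.

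\begin{cor}
Let $\varpi$ satisfy \eqref{D}. There is $C=C(X,\rho,\varpi)$ such that, for every smooth K\"ahler metric $\omega=\rho+\ddc v$ with $[v]_\varpi\le1$ and every smooth function $\varphi$,
\[
\osc\varphi\le C\|\Delta_\omega\varphi\|_\infty .
\]
In particular, the Green function of $\omega$ is uniformly bounded in $L^1(\omega^n)$, and the first nonzero eigenvalue of $-\Delta_\omega$ is at least $1/C$.
\end{cor}

\begin{proof}
Assume $|\Delta_\omega\varphi|\le1$ and $\int\varphi\,\omega^n=0$. Put $M=\osc\varphi$ and $C_1=1+\osc v$. Let $\delta=\delta(2)<\int\omega^n$ be given by Lemma \ref{lem:glue}.

If $E=\{\varphi>t\}$ has $\omega$-volume at most $\delta$, take $\psi$ as in that lemma. By (T4), $\Delta_\omega(\psi-v)\ge n$ on $E$. The maximum principle for $\varphi+\psi-v$ gives $\sup\varphi\le t+C_1$. The same argument applies to $-\varphi$. Consequently, if $M>8C_1$, the function $f=\varphi/M$ satisfies $|f|\le1$ and $\int f^2\omega^n\ge\delta/16$.

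For small $\eps>0$, solve $(\rho+\ddc u)^n=a_\eps^{-1}(1+\eps f)^n\omega^n$. Here $1\le a_\eps\le1+C\eps^2$, because $f$ has mean zero. Theorem \ref{thm:compact} bounds $\osc u$. By the arithmetic--geometric mean inequality, $\Delta_\omega(u-v)\ge n\eps f-C\eps^2$. Multiply by $1+f\ge0$ and integrate:
\[
\frac{n\eps\delta}{16}-C\eps^2\le\int_X(u-v)\,\Delta_\omega f\;\omega^n\le\frac CM .
\]
Fixing $\eps$ small bounds $M$. The last two assertions follow by duality and by applying the estimate to an eigenfunction.
\end{proof}

\begin{rem}
We have not determined the threshold for complex $m$-Hessian equations with $2\le m<n$. For these equations, \cite[Theorem 3]{CZ} gives continuous solutions when $\int_0\varpi(t)^{1/m}\,dt/t<\infty$. Our iteration uses the exponential estimate (T2), which is special to $m=n$.
\end{rem}

\begin{thebibliography}{99}
\bibitem{ACKPZ} P. {\AA}hag, U. Cegrell, S. Ko{\l}odziej, H. H. Pham, A. Zeriahi, Partial pluricomplex energy and integrability exponents of plurisubharmonic functions, Adv. Math. 222 (2009).
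\bibitem{CZ} M. Charabati, A. Zeriahi, The continuous subsolution problem for complex Hessian equations, arXiv:2007.10194.
\bibitem{Cont} Continuous Dirichlet solvability for complex Monge--Amp\`ere measures on bounded domains in $\C^n$, arXiv:2612.08986.
\bibitem{DDGHKZ} J.-P. Demailly, S. Dinew, V. Guedj, H. H. Pham, S. Ko{\l}odziej, A. Zeriahi, H\"older continuous solutions to Monge--Amp\`ere equations, J. Eur. Math. Soc. 16 (2014).
\bibitem{Din} S. Dinew, An inequality for mixed Monge--Amp\`ere measures, Math. Z. 262 (2009).
\bibitem{DGZ} S. Dinew, V. Guedj, A. Zeriahi, Open problems in pluripotential theory, Complex Var. Elliptic Equ. 61 (2016); arXiv:1511.00705.
\bibitem{FMW} H. Fang, B. Ma, J. Wu, Determinantal capacity and $L^\infty$ estimates, arXiv preprint, September 2026.
\bibitem{For} F. Forstneri\v c, Stein Manifolds and Holomorphic Mappings, 2nd ed., Springer, 2017.
\bibitem{Gav} B. Gaveau, M\'ethodes de contr\^ole optimal en analyse complexe I, J. Funct. Anal. 25 (1977).
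\bibitem{GT} V. Guedj, T. D. T\^o, K\"ahler families of Green's functions, J. \'Ec. polytech. Math. 12 (2025).
\bibitem{GZ07} V. Guedj, A. Zeriahi, The weighted Monge--Amp\`ere energy of quasiplurisubharmonic functions, J. Funct. Anal. 250 (2007).
\bibitem{GZ17} V. Guedj, A. Zeriahi, Degenerate Complex Monge--Amp\`ere Equations, EMS Tracts in Mathematics 26, 2017.
\bibitem{GPS} B. Guo, D. H. Phong, J. Sturm, Green's functions and complex Monge--Amp\`ere equations, J. Differential Geom. 127 (2024).
\bibitem{GPT} B. Guo, D. H. Phong, F. Tong, On $L^\infty$ estimates for complex Monge--Amp\`ere equations, Ann. of Math. 198 (2023).
\bibitem{Kol95} S. Ko{\l}odziej, The range of the complex Monge--Amp\`ere operator II, Indiana Univ. Math. J. 44 (1995).
\bibitem{Kol98} S. Ko{\l}odziej, The complex Monge--Amp\`ere equation, Acta Math. 180 (1998).
\bibitem{KN} S. Ko{\l}odziej, N. C. Nguyen, A remark on the continuous subsolution problem for the complex Monge--Amp\`ere equation, Acta Math. Vietnam. 45 (2020).
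\bibitem{LM} T. J. Lyons, H. P. McKean, Winding of the plane Brownian motion, Adv. Math. 51 (1984).
\bibitem{Ngu20} N. C. Nguyen, On the H\"older continuous subsolution problem for the complex Monge--Amp\`ere equation, II, Anal. PDE 13 (2020).
\bibitem{Ros} J.-P. Rosay, Poletsky theory of disks on holomorphic manifolds, Indiana Univ. Math. J. 52 (2003).
\bibitem{SS} Z. Sui, W. Sun, On $L^\infty$ estimate for complex Hessian quotient equations on compact K\"ahler manifolds, J. Geom. Anal. 33 (2023).
\bibitem{Tos} V. Tosatti, Regularity of envelopes in K\"ahler classes, Math. Res. Lett. 25 (2018).
\bibitem{Wer} J. Wermer, Polynomially convex hulls and analyticity, Ark. Mat. 20 (1982).
\bibitem{Yau} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I, Comm. Pure Appl. Math. 31 (1978).
\end{thebibliography}

\end{document}
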